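\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.05in]{geometry}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\Q}{\mathrm{Q}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\epsilon}
\newcommand{\bw}{\mathbf{w}}
\renewcommand{\Cap}{\mathrm{Cap}}
\newcommand{\Gr}{\mathrm{Gr}\,}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cO}{\mathscr{O}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Multi-point hitting probabilities for systems of non-linear
stochastic heat equations}
\author{Claude}
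\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u$ solve a system of $d$ stochastic heat equations on $[0,1]$ with
bounded measurable drift and uniformly elliptic multiplicative space-time
white noise. For every $k\ge1$ and every Borel set $\Gamma$, we determine, up
to constant factors, the probability that $\Gamma$ contains a configuration
$((t_i,x_i,u(t_i,x_i)))_{i\le k}$ of $k$ separated points of the graph of $u$.
It is comparable to a thermal capacity of $\Gamma$ that does not depend on the
coefficients. A special case with $k=1$ closes the gap between capacity and
Hausdorff measure in a theorem of Dalang, Khoshnevisan and Nualart. For
$k\ge2$ we obtain exact criteria for the places and times at which the
solution intersects itself.
\end{abstract}

\section{Introduction}

Let $\dot W$ be an $\R^d$-valued space-time white noise on $[0,T]\times[0,1]$.
Let $b:\R^d\to\R^d$ be a bounded Borel function, and let
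$\sigma:\R^d\to\R^{d\times d}$ be Lipschitz, with $\sigma$ and the inverse
matrix $\sigma^{-1}$ bounded. We study the system
\begin{equation}\label{spde}
 \partial_tu=\partial_x^2u+\sigma(u)\dot W+b(u),\qquad u(0,\cdot)=0,
\end{equation}
with Neumann boundary conditions. A solution is a continuous field, adapted to
a filtration $(\cF_t)$ for which $W$ is a white noise, such that
\[
 u(t,x)=\int_0^t\!\!\int_0^1G_{t-r}(x,y)
 \big[\sigma(u(r,y))\,W(dr\,dy)+b(u(r,y))\,dy\,dr\big],
\]
where $G$ is the Neumann heat kernel. For $b\equiv0$ there is a pathwise
unique solution (\textsc{Walsh} \cite{Walsh}). By Girsanov's theorem, weak
existence and uniqueness in law hold for general $b$.

For constant $\sigma$ and Lipschitz $b$, \textsc{Dalang, Khoshnevisan, and
E.~Nualart} \cite[Theorem 1.1]{DKN07} proved that $u$ hits a set
$A\subset\R^d$ with positive probability if $\Cap_{d-6}(A)>0$, and almost
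surely misses $A$ if the $(d-6)$-dimensional Hausdorff measure of $A$ is zero.
The index becomes $d-2$ if $t$ is fixed and $d-4$ if $x$ is fixed. For smooth
non-constant $\sigma$ they obtained such results with an arbitrarily small
loss in the index \cite{DKN09}. \textsc{Dalang and Pu} \cite{DP} removed the
loss from the lower bound. \textsc{Dalang, D.~Nualart, and Pu} \cite{DNP}
removed it from the Hausdorff measure bound, for systems on the line with
independent components.

Hausdorff measure bounds leave the critical cases undecided, and these have
been studied one at a time. For the linear equation, \textsc{Mueller and
Tribe} \cite{MT} found the exact dimensions for hitting points, for double
points and for simultaneous double points; see \cite{DMX17,DLMX} for other
Gaussian fields. Polarity of points for non-linear systems with $d=6$ is the
subject of \cite{DMX21,LX23}.

More generally, one asks for which sets $E_1,\dots,E_k$ and $A$ the
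intersection $u(E_1)\cap\dots\cap u(E_k)\cap A$ can be non-empty
(\textsc{Xiao} \cite{Xiao}). For Gaussian fields, \textsc{Chen and Xiao}
\cite{CX} give bounds that again involve a capacity on one side and a
Hausdorff measure on the other. Exact criteria are available for
intersections of Markov processes (\textsc{Fitzsimmons and Salisbury}
\cite{FS}) and, when $k=1$, for Brownian motion and the Brownian sheet
\cite{Doob,KS,KX,LX25}, where thermal capacity appears. See \cite{Loop} for
recent capacity criteria for loop soups and SLE.

Our aim is a single estimate that answers all of these questions for
\eqref{spde}. We write $p=(t,x)$ for a space-time point, $w=(p,z)$ for a point
of $\R^2\times\R^d$, and $\Gr u=\{(p,u(p))\}$ for the graph of $u$. Let
$\mathscr D_k$ be the set of all $\bw=(w_1,\dots,w_k)$ such that
$p_1,\dots,p_k$ are distinct points of $]0,T]\times[0,1]$. We say that $u$
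\emph{hits} $\Gamma\subset\mathscr D_k$ if $(\Gr u)^k\cap\Gamma\ne\varnothing$,
and that $\Gamma$ is \emph{polar} if this has probability zero. The thermal
capacity $\Cap$ and the Riesz capacities $\Cap_\beta$ are defined at the end
of this section.

\begin{theorem}\label{main}
Let $d,k\ge1$ and let $\mathscr C\subset\mathscr D_k$ be compact. There is a
finite constant $C$ such that for all Borel sets $\Gamma\subset\mathscr C$,
\[
 C^{-1}\Cap(\Gamma)\le\P\{u\text{ hits }\Gamma\}\le C\,\Cap(\Gamma).
\]
In particular, a Borel set $\Gamma\subset\mathscr D_k$ is polar if and only if
$\Cap(\Gamma)=0$.
\end{theorem}

No product structure or regularity of $\Gamma$ is required, and the times
$t_1,\dots,t_k$ may coincide. Three choices of $\Gamma$ with $k=1$ give the
sharp form of \cite[Theorem 1.1]{DKN07}.

\begin{corollary}\label{cor1}
Fix $M>0$, non-trivial compact intervals $I\subset\,]0,T]$ and
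$J\subset[0,1]$, and $(t,x)\in I\times J$. Uniformly over Borel sets
$A\subset[-M,M]^d$:
\begin{itemize}
\item[\rm(a)] $\P\{u(I\times J)\cap A\ne\varnothing\}\asymp\Cap_{d-6}(A)$;
\item[\rm(b)] $\P\{u(\{t\}\times J)\cap A\ne\varnothing\}\asymp\Cap_{d-2}(A)$;
\item[\rm(c)] $\P\{u(I\times\{x\})\cap A\ne\varnothing\}\asymp\Cap_{d-4}(A)$.
\end{itemize}
\end{corollary}

Here are two consequences with $k\ge2$. A $k$-multiple point of a function is
a value that it takes at $k$ distinct arguments.

\begin{corollary}\label{cor2}
Let $A\subset\R^d$ and $F\subset\,]0,T]$ be Borel sets.
\begin{itemize}
\item[\rm(a)] $A$ contains a $k$-multiple point of $u$ with positive
probability if and only if $A$ has positive capacity for the kernel
$({\rm K}_{d-6})^k$. For $d>6$, this means that $\Cap_{k(d-6)}(A)>0$.
\item[\rm(b)] With positive probability, $u(t,\cdot)$ has a $k$-multiple point
for some $t\in F$, if and only if $\Cap_{((k-1)d-2k)/4}(F)>0$.
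\end{itemize}
\end{corollary}

For instance, simultaneous $k$-multiple points can occur exactly when
$(k-1)d<2k+4$. For $k=2$ this is the condition $d\le7$ that \cite{MT} found
for the linear equation.

The proofs are arranged as follows. Section \ref{s2} gives the lower bound for
$k$ independent solutions, by a second-moment argument. Section \ref{s3} gives
the upper bound for $k=1$. Its model is the capacity estimate of
\textsc{Lyons} \cite{Lyons} for percolation on trees, together with the idea
of size-biasing \cite{LPP}. In both sections we freeze $\sigma$ at the target
value, as in the classical parametrix method, and need no Malliavin calculus.
Section \ref{s4} treats $k$ fields that are independent after a change of
measure. H\"older's inequality would cost a power of the capacity here, as it
does in \cite[Section 5]{DKN07}; we show that only a constant is lost. In
Section \ref{s5} we couple $k$ pieces of one solution with such fields and
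prove the results above. Facts about energy are collected in the Appendix.

We end with definitions and notation. Set
\[
 \Delta(p,p')=|t-t'|^{1/2}+|x-x'|,\qquad
 D(w,w')=\Delta(p,p')^{1/2}\vee|z-z'|.
\]
Both are metrics, and $\mathscr B(w,r)$ denotes a closed $D$-ball. Let
$g_v(z)=(2\pi v)^{-d/2}e^{-|z|^2/(2v)}$. For $\e\in\,]0,1]$ and $\lambda>0$,
\[
 \cK_{\e,\lambda}(\bw,\bw')=\prod_{i=1}^k
 g_{\lambda(\Delta(p_i,p_i')+\e)}(z_i-z_i'),\qquad
 \cE_{\e,\lambda}(\mu)=\iint\cK_{\e,\lambda}\,d\mu\,d\mu .
\]
We omit $\lambda$ when it equals $1$. With infima over probability measures
with compact support in $\Gamma$, define
\begin{equation}\label{capdef}
 \Cap(\Gamma)=\Big[\inf_\mu\,\sup_{\e}\cE_\e(\mu)\Big]^{-1},\qquad
 \Cap^{\e}(\Gamma)=\Big[\inf_\mu\cE_\e(\mu)\Big]^{-1}.
\end{equation}
The supremum is an increasing limit as $\e\downarrow0$ (Lemma \ref{A1}). The
parameter $\e$ accounts for the diagonal $p_i=p_i'$; for example,
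$\Cap(\{p\}\times A)$ is the Lebesgue measure of $A$. The Riesz capacity is
$\Cap_\beta(A)=[\inf_\mu\iint{\rm K}_\beta(|z-z'|)\,d\mu\,d\mu]^{-1}$, where
${\rm K}_\beta(r)$ equals $r^{-\beta}$, $\log(e+1/r)$ or $1$ according as
$\beta>0$, $\beta=0$ or $\beta<0$.

These capacities are inner regular by definition. Hitting probabilities of
random compact sets are inner regular on Borel sets, by Choquet's
capacitability theorem. It therefore suffices to consider compact targets.

The norm and inner product of a space $L^2$ of functions are $\|\cdot\|$ and
$\langle\cdot,\cdot\rangle$. For random variables,
$\|X\|_q=\E[|X|^q]^{1/q}$ and $\|X\|_{q,s}=\E[|X|^q\mid\cF_s]^{1/q}$, always
with $q\ge2$. Constants $c,C\in\,]0,\infty[$ may change from line to line and
may depend on $d,k,T,M,\sigma,b$, but never on $\e$. Finally,
\[
 S(\delta,M)=[\delta,T]\times[0,1]\times[-M,M]^d,\qquad
 [f]=\sup_{y\ne y'}\frac{|f(y)-f(y')|}{|y-y'|^{1/4}},\qquad
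 \Xi_s=[u(s,\cdot)].
\]

\section{Lower Bounds on Hitting Probabilities}\label{s2}

In this section and the next, $b\equiv0$, and we allow a non-random initial
condition $u_0$ with $[u_0]<\infty$.

\begin{theorem}\label{lower}
Let $u^1,\dots,u^k$ be independent solutions with $u_0=0$, and fix $t_0,M>0$.
There is $c>0$ such that for all compact $\Gamma\subset S(t_0,M)^k$,
\[
 \P\{(\Gr u^1\times\dots\times\Gr u^k)\cap\Gamma\ne\varnothing\}
 \ge c\,\Cap(\Gamma).
\]
\end{theorem}

The proof needs some preparation, which is also used in Section \ref{s3}.
The method of images and the cosine expansion give, for $0<\ell\le3T$,
\begin{equation}\label{heat}
\begin{gathered}
 G_\ell(x,x)\ge c\ell^{-1/2},\qquad
 G_\ell(x,y)\le C\ell^{-1/2}e^{-c(x-y)^2/\ell},\qquad
 [G_\ell(x,\cdot)]\le C\ell^{-5/8},\\
 \|\partial_xG_\ell(x,\cdot)\|\le C\ell^{-3/4},\qquad
 \|\partial_\ell G_\ell(x,\cdot)\|\le C\ell^{-5/4}.
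\end{gathered}
\end{equation}
By reflection, the heat semigroup does not increase $[\,\cdot\,]$. If
$N(t,x)=\int_s^t\int_0^1G_{t-r}(x,y)\phi(r,y)W(dr\,dy)$ with $\phi$ bounded
and predictable, then
\begin{equation}\label{conv}
 \|N(p)-N(p')\|_{q,s}\le C_q\Delta(p,p')^{1/2},\qquad
 \big\|[N(t,\cdot)]\big\|_{q,s}\le C_q(t-s)^{1/10}.
\end{equation}
The first bound is the usual consequence of Burkholder's inequality. Since
$N(s,\cdot)=0$, it bounds spatial increments by
$C_q|x-x'|^{3/10}(t-s)^{1/10}$, and Kolmogorov's theorem gives the second.

Fix $w=((t,x),z)$ with $t>\e^2$, and put $a=\sigma\sigma^\top$. For $s<t$ let
\[
 m_s(p)=\int_0^1G_{t-s}(x,y)u(s,y)\,dy,\qquad
 v_s=\int_s^t\|G_{t-r}(x,\cdot)\|^2dr,\qquad
 \alpha_s=-\frac{d}{ds}\log v_s.
\]
Then $dm_s(p)=\int_0^1G_{t-s}(x,y)\sigma(u(s,y))W(ds\,dy)$,
$v_s\asymp(t-s)^{1/2}$ and $\alpha_s\asymp(t-s)^{-1}$. Note that
$\int_s^t\alpha_rv_r^\gamma\,dr=v_s^\gamma/\gamma$ for $\gamma>0$. Define
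\[
 Y_s=v_s^{-1/2}(z-m_s(p)),\qquad
 h_s=v_s^{-d/2}\exp\big(-\tfrac12Y_s\cdot a(z)^{-1}Y_s\big).
\]
By It\^o's formula,
\begin{equation}\label{ito}
 dh_s=h_s\Big(\int_0^1(\theta_s+\zeta_s)(y)\cdot W(ds\,dy)+e_s\,ds\Big),
\end{equation}
where, with $G=G_{t-s}(x,y)$ and $u=u(s,y)$,
\begin{gather*}
 \theta_s(y)=v_s^{-1/2}G\,\sigma(u)^{-1}Y_s,\qquad
 \zeta_s(y)=v_s^{-1/2}G\,\big(\sigma(u)^\top a(z)^{-1}-\sigma(u)^{-1}\big)Y_s,\\
 e_s=\frac1{2v_s}\int_0^1G^2\operatorname{tr}\Big[\big(a(u)-a(z)\big)
 \big(a(z)^{-1}Y_sY_s^\top a(z)^{-1}-a(z)^{-1}\big)\Big]dy.
\end{gather*}
The matrices $a(u)-a(z)$ and $\sigma(u)^\top a(z)^{-1}-\sigma(u)^{-1}$ have
norm at most $C(1\wedge|u-z|)$, and
$|u-z|\le C\Xi_s(|x-y|^{1/4}+v_s^{1/4})+v_s^{1/2}|Y_s|$. Hence
\begin{equation}\label{err}
 |e_s|+\|\zeta_s\|^2\le C\alpha_s(1+|Y_s|)^3(1+\Xi_s)\,v_s^{1/4}.
\end{equation}
\emph{From now on $v,Y,h$ are stopped at time $t-\e^2$, and
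$\alpha,\theta,\zeta,e$ are set to zero afterwards.} Primes denote the same
objects for a second point $w'$.

Let $H$ be the stochastic exponential of $\iint\theta\cdot dW$, and let
$\P^w=H_T\P$. Let $\P^{w,w'}$ be defined in the same way from
$\theta+\theta'$. These are probability measures: $\sup_s|m_s(p)|$ has
Gaussian tails, so Novikov's condition holds on short time intervals. Under
$\P^w$ the equation acquires the drift $v_s^{-1/2}G_{t-s}(x,\cdot)Y_s$. The
interaction between $w$ and $w'$ is measured by
\[
 \kappa_r=G_{t+t'-2r}(x,x')(v_rv_r')^{-1/2}\1_{\{r<t\wedge t'-\e^2\}},
 \qquad\text{since}\quad
 |\langle\theta_r,\theta_r'\rangle|+|\langle\zeta_r,\theta_r'\rangle|
 \le C\kappa_r|Y_r||Y_r'|.
\]
Put $\vartheta=\Delta(p,p')+\e$. By \eqref{heat},
$\kappa_r\le C(t\wedge t'-r)^{-1/4}\vartheta^{-3/2}$, so
\begin{equation}\label{kappa}
 \int_s^T\kappa_r\,dr\le C\big((t\wedge t'-s)^+/\vartheta^2\big)^{3/4}.
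\end{equation}

\begin{lemma}\label{pin}
Suppose that $\int_s^T\kappa_r\,dr\le K$, and let $X=\log(h/H)$.
\begin{itemize}
\item[\rm(a)] Under $\P^{w,w'}$, for $r\ge s$,
$\|Y_r\|_{q,s}+\|Y_r'\|_{q,s}\le C_K(|Y_s|+|Y_s'|+\sqrt q)$.
\item[\rm(b)] On $\{|Y_s|+|Y_s'|+\Xi_s(v_s+v_s')^{1/4}\le R\}$, we have
$\E^{w,w'}[\sup_{r\ge s}|X_r-X_s|\mid\cF_s]\le C_{K,R}$.
\item[\rm(c)] On the same event,
$\E[h_\tau h_\tau'\mid\cF_s]\ge c_{K,R}\,h_sh_s'$ for all stopping times
$\tau\in[s,T]$.
\end{itemize}
Parts {\rm(a)} and {\rm(b)} also hold under $\P^w$, with $\kappa$ and all
primed terms deleted.
\end{lemma}

\begin{proof}
(a) Apply It\^o's formula to $(z-m_r(p))/v_r$. The drift due to $\theta$
cancels the derivative of $1/v_r$. Multiplying by $v_r^{1/2}$, we find
\[
 |Y_r|\le|Y_s|+|\xi_r|+\int_s^r\kappa_\ell|Y_\ell'|\,d\ell,
\]
where $\xi_r$ is a stochastic integral with quadratic variation at most
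$Cv_r\int_s^r\alpha_\ell v_\ell^{-1}d\ell\le C$. Thus
$\|\xi_r\|_{q,s}\le C\sqrt q$. Add the corresponding inequality for $Y'$ and
use Gronwall's lemma.

(b) The mild equation started at time $s$ and \eqref{heat} show that
\[
 \Xi_r\le\Xi_s+[N(r,\cdot)]
 +C\int_{s\wedge t}^t(t-\ell)^{-7/8}|Y_\ell|\,d\ell
 +C\int_{s\wedge t'}^{t'}(t'-\ell)^{-7/8}|Y'_\ell|\,d\ell,
\]
with $N$ as in \eqref{conv}. Therefore $\|\Xi_r\|_{q,s}\le\Xi_s+C_{K,R,q}$. By
\eqref{err} and (a), the conditional expectation of
$\int_s^T(|e_r|+\|\zeta_r\|^2+\kappa_r|Y_r||Y_r'|)\,dr$ is at most $C_{K,R}$.
If $\tilde W$ is the white noise under $\P^{w,w'}$, then
\[
 dX_r=\int_0^1\zeta_r\cdot\tilde W(dr\,dy)
 +\big(e_r-\tfrac12\|\zeta_r\|^2+\langle\zeta_r,\theta_r'\rangle\big)dr,
\]
and Doob's inequality gives (b).

(c) The density process of $\P^{w,w'}$ is
$HH'\exp(-\int_0^\cdot\langle\theta,\theta'\rangle)$. Consequently,
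\[
 \E[h_\tau h_\tau'\mid\cF_s]=h_sh_s'\,\E^{w,w'}\Big[\exp\Big(X_\tau-X_s
 +X_\tau'-X_s'+\int_s^\tau\langle\theta_r,\theta_r'\rangle\,dr\Big)
 \Bigm|\cF_s\Big].
\]
Now use Jensen's inequality, (a) and (b).
\end{proof}

In the rest of this section $u_0=0$, $w,w'\in S(t_0,M)$, $\e^2<t_0$, and
constants may depend on $t_0$. Then $|Y_0|\le C$ and $h_0\asymp1$. By Lemma
\ref{pin} with $s=0$, there is $C_0$ such that
\[
 \Omega(w)=\{|Y_T|\le C_0,\ H_r\le C_0h_r\text{ for all }r\}
 \quad\text{satisfies}\quad\P^w(\Omega(w))\ge\tfrac12 .
\]

\begin{lemma}\label{two}
There is a constant $\lambda\ge1$ such that
$\E[H_TH_T';\Omega(w)\cap\Omega(w')]\le Cg_{\lambda\vartheta}(z-z')$.
\end{lemma}

\begin{proof}
Assume that $t'\le t$, and let $s=t-\max(\e^2,c_1\vartheta^2)$, where
$c_1\le1$ is a small constant. Then $s\ge0$ and $v_s\asymp\vartheta$. By
\eqref{kappa} and Lemma \ref{pin}(a), under $\P^{w,w'}$,
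\[
 \Big\|\int_s^T\langle\theta_r,\theta_r'\rangle\,dr\Big\|_{q,s}
 \le Cc_1^{3/4}(|Y_s|^2+|Y_s'|^2+q),
\]
with $C$ independent of $c_1$. Summing the exponential series gives
$\E[H_TH_T'\mid\cF_s]\le CH_sH_s'e^{\eta(|Y_s|^2+|Y_s'|^2)}$, where
$\eta\to0$ as $c_1\to0$. On $\Omega(w)$ we have
$H_s\le C_0v_s^{-d/2}e^{-c|Y_s|^2}$. Under $\P^{w'}$ we have
$\|Y_s'\|_q\le C\sqrt q$. We can thus fix $c_1$ so small that, by the
Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
 \E[H_TH_T';\Omega(w)]\le C\vartheta^{-d/2}
 \big(\E^{w'}e^{-c|z-m_s(p)|^2/\vartheta}\big)^{1/2}.
\end{equation}

We claim that $\|m_s(p)-z'\|_q\le C\sqrt{q\vartheta}$ under $\P^{w'}$. Let
$s'=(t'-\vartheta^2)^+\le s$. Lemma \ref{pin}(a) gives this bound for
$m_{s'}(p')-z'$. Moreover,
$m_s(p)-m_{s'}(p')=\iint\Lambda_r(y)\sigma(u)\,W(dr\,dy)$, where
\[
 \Lambda_r=G_{t-r}(x,\cdot)\1_{\{r<s\}}-G_{t'-r}(x',\cdot)\1_{\{r<s'\}}.
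\]
By \eqref{heat}, $\|\Lambda_r\|\le C\vartheta(t'-r)^{-3/4}$ for $r<s'$, and
$\|\Lambda_r\|\le C\vartheta^{-1/2}$ for $s'\le r<s$. As
$s-s'\le2\vartheta^2$,
\[
 \int_0^T\|\Lambda_r\|^2dr\le C\vartheta,\qquad
 \int_0^{t'}\|\Lambda_r\|(t'-r)^{-1/2}dr\le C\vartheta^{1/2}.
\]
The first integral controls the martingale part under $\P^{w'}$. The second
controls the drift part, because $\|\theta_r'\|\le C(t'-r)^{-1/2}|Y_r'|$. This
proves the claim. Hence
$\P^{w'}\{|m_s(p)-z'|\ge|z-z'|/2\}\le Ce^{-c|z-z'|^2/\vartheta}$, and the lemma
follows from \eqref{cs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Suppose that $\Cap(\Gamma)>0$. Since $\cK_\e$ is continuous, there is a
finitely supported probability measure $\mu$ on $\Gamma$ with
$\cE_\e(\mu)\le2/\Cap(\Gamma)$. Let
\[
 J_\e=\int\prod_{i=1}^kH^i_T(w_i)\1_{\Omega^i(w_i)}\,\mu(d\bw),
\]
where the superscript refers to $u^i$. Then $\E J_\e\ge2^{-k}$. By Lemmas
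\ref{two} and \ref{A1}(b),
$\E J_\e^2\le C\cE_{\e,\lambda}(\mu)\le C/\Cap(\Gamma)$. Therefore
$\P\{J_\e>0\}\ge c\,\Cap(\Gamma)$. If $J_\e>0$, then some $\bw\in\Gamma$
satisfies $|z_i-m^i_{t_i-\e^2}(p_i)|\le C\sqrt\e$ for all $i$. By continuity,
$m^i_{t-\e^2}(p)\to u^i(p)$ uniformly in $p$. Since $\Gamma$ is compact, it is
hit on the event $\limsup_n\{J_{1/n}>0\}$.
\end{proof}

\section{Upper Bounds on Hitting Probabilities}\label{s3}

We now take $k=1$. In Section \ref{s4} the next result is applied on short
time intervals, so the polynomial dependence on $\delta$ matters.

\begin{theorem}\label{upper}
There are finite constants $C,\beta$ such that if $0<\delta\le1\wedge T$ and
$[u_0]\le\delta^{-1/32}$, then for all compact $\Gamma\subset S(\delta,M)$,
\[
 \P\{\Gr u\cap\Gamma\ne\varnothing\}\le C\delta^{-\beta}\Cap(\Gamma).
\]
\end{theorem}

In this section $c$ and $C$ do not depend on $\delta$ or $u_0$, and $B$ stands
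for any quantity of the form $C\delta^{-\beta}$. Let $r_j=2^{-j}$, and let
$j_0$ be the least integer with $2r_{j_0}^4\le\delta$. Fix $n>j_0$ and take
$\e=(r_n/16)^2$. For $w\in S(\delta,M)$ put
\[
 s_j=s_j(p)=t-2r_j^4,\qquad
 R_j(p)=\{p'\in\R\times[0,1]:|t'-t|\le r_j^4,\ |x'-x|\le r_j^2\}.
\]
If $j_0\le j\le n$ and $p'\in R_j(p)$, then
$v_{s_j}\asymp v'_{s_j}\asymp r_j^2$ and
\begin{equation}\label{order}
 s_{j-1}(p')<s_j(p)<s_{j+1}(p')<t'-\e^2.
\end{equation}
We need two lemmas. The first says that $h$ is nearly a supermartingale.

\begin{lemma}\label{super}
If $(t-2\delta)^+\le s\le t-\e^2$, $F\in\cF_s$, and $\tau\in[s,T]$ is a
stopping time, then $\E[h_\tau;F]\le C(\E[h_s;F]+v_s)$.
\end{lemma}

\begin{proof}
For $r\ge s$, \eqref{conv} gives
\begin{equation}\label{Xi}
 \|\Xi_r\|_q\le C_q\delta^{-1/32}\le C_qv_r^{-1/16}.
\end{equation}
Use \eqref{err}, separately on $\{\Xi_r\le v_r^{-1/8},|Y_r|\le v_r^{-1/48}\}$
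and on its complement. We obtain
\[
 h_r|e_r|\le C\alpha_r(v_r^{1/16}h_r+\xi_r),\qquad
 \xi_r=v_r^{-d/2}(1+\Xi_r)\big(e^{-cv_r^{-1/24}}+\1_{\{\Xi_r>v_r^{-1/8}\}}\big),
\]
and $\E\xi_r\le Cv_r$ by \eqref{Xi}. By \eqref{ito},
$y(r)=\E[h_{r\wedge\tau};F]$ satisfies
$y(r)\le y(s)+Cv_s+C\int_s^r\alpha_\ell v_\ell^{1/16}y(\ell)\,d\ell$.
Gronwall's lemma finishes the proof.
\end{proof}

The second lemma controls the local oscillation by earlier values of $h$. With
$N=d+3$, let
\[
 O_j=r_j^{-1}\sup_{p'\in R_j(p)}|m_{s_j}(p')-m_{s_j}(p)|,\qquad
 \Pi_j=r_j^{-d}\,\frac{(1+O_j)^{2N+1}}{(1+|Y_{s_j}|)^{2N}}.
\]

\begin{lemma}\label{lyap}
Let $\tau\le T$ be a stopping time, and put
$f_j=\E[h_{s_j};\tau\ge s_j]+r_j$. For $j_0\le j\le n$,
\begin{gather}
 \E[\Pi_j;\tau\ge s_j]\le Br_j^2+C\sum_{i=j_0}^j4^{i-j}f_i,\label{ly1}\\
 \P\{\Gr u\cap\mathscr B(w,r_j)\ne\varnothing,\ \tau\ge s_j\}
 \le Cr_j^d\,\E[\Pi_j;\tau\ge s_j].\label{ly2}
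\end{gather}
\end{lemma}

\begin{proof}
Fix $p'\in R_j(p)$. For $s_{j_0}\le s\le s_j$, let $M_s$ be either
$r_j^2\partial_{x'}m_s(p')$ or $r_j^4\partial_{t'}m_s(p')$. By \eqref{heat},
this is a martingale whose quadratic variation has rate at most
$C\alpha_sr_j^4/v_s$. For $\eta\in\,]0,1]$ let
$Z_s=\eta v_s^{1/4}r_j^{-3/2}M_s$. Then $Z$ has drift $-\frac14\alpha_sZ_s$ and
quadratic variation rate at most $C\eta^2\alpha_s$. Likewise $Y$ has drift
$\frac12\alpha_sY_s$ and quadratic variation rate at most $C\alpha_s$. For
$L\ge N+1$, the drift of
\[
 \psi_s=v_s^{-d/2}(1+|Y_s|^2)^{-N}(1+|Z_s|^2)^L
\]
is therefore at most $\alpha_s\psi_s$ times
\[
 \Big(\frac d2-\frac{N|Y_s|^2}{1+|Y_s|^2}+\frac{C_1}{1+|Y_s|^2}\Big)
 -\frac L2\,\frac{|Z_s|^2}{1+|Z_s|^2}+C_L\eta,
\]
where $C_1$ does not depend on $L$. The expression in parentheses is at most
$-2$ when $|Y_s|$ exceeds a constant $C_2$. Choose $L$ with
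$d/2+C_1-L/4\le-2$, and then $\eta$ with $C_L\eta\le1$. The whole expression is
now at most $-1$, unless $|Y_s|\le C_2$ and $|Z_s|\le1$; in that case
$\psi_s\le Ch_s$. So $\psi$ has drift at most $\alpha_s(Ch_s-\psi_s)$, and
$\psi/v$ has drift at most $C\alpha_sh_s/v_s$.

By Lemma \ref{super}, $\E[h_s;\tau\ge s]\le Cf_i$ for $s\in[s_i,s_{i+1}]$. The
derivatives of $G$ integrate to zero, so \eqref{heat} gives
$|Z_{s_{j_0}}|\le B\,\Xi_{s_{j_0}}$, whence $\E\psi_{s_{j_0}}\le B$. Optional
stopping at $\tau\wedge s_j$, on the event $\{\tau\ge s_{j_0}\}$, yields
\[
 r_j^{-2}\,\E[\psi_{s_j};\tau\ge s_j]\le B+C\sum_{i=j_0}^jr_i^{-2}f_i.
\]
Rescale $R_j(p)$ to a rectangle with sides between $1$ and $2$. Since $2L>2$,
Morrey's inequality bounds $O_j^{2L}$ by a constant times the average over
$p'\in R_j(p)$ of $|M_{s_j}/r_j|^{2L}$, summed over the two choices of $M$.
As $|M_{s_j}/r_j|\asymp|Z_{s_j}|$, this proves \eqref{ly1}.

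Let $\xi=r_j^{-1}\sup|u(p')-m_{s_j}(p')|$, the supremum being over
$p'\in R_j(p)$ with $t'\le T$. By \eqref{conv} and Kolmogorov's theorem on the
rescaled rectangle, $\|\xi\|_{2N,s_j}\le C$. If the graph meets
$\mathscr B(w,r_j)$, then $1+|Y_{s_j}|\le C(1+O_j+\xi)$. The conditional Markov
inequality gives \eqref{ly2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
We shall stop a weighted sum of the processes $h(w)$ when it reaches a fixed
level. We then show that stopping is unlikely, and that hitting without
stopping is unlikely too.

\medskip\noindent\emph{Step 1: an equilibrium measure.}
Cutting $\Gamma$ into at most $B$ compact pieces, we may assume that its
$D$-diameter is at most $r_{j_0}/8$. Let $\Gamma_n\subset\Gamma$ be a finite
$r_n/4$-net. For $w\in\Gamma_n$ define
\begin{align*}
 \cA_j(w)&=\{w'\in\Gamma_n:D(w,w')\le r_j/4,\ \Delta(p,p')^{1/2}\ge r_j/16\}
 \qquad(j_0\le j<n),\\
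 \cA_n(w)&=\{w'\in\Gamma_n:D(w,w')\le r_n/4\}.
\end{align*}
A point lies in at most four of these sets. The symmetric kernel
$\cK^\flat(w,w')=\sum_jr_j^{-d}\1_{\cA_j(w)}(w')$ satisfies
$\cK^\flat\ge c\,\vartheta^{-d/2}\1_{\{|z-z'|^2\le\vartheta\}}$. To see this,
use the term $j=n$ if $\vartheta^{1/2}\le r_n/4$, and otherwise the term with
$r_j/8<\vartheta^{1/2}\le r_j/4$.

By Lemma \ref{A1}(c), the minimal $\cK^\flat$-energy of a probability measure
on $\Gamma_n$ is at least $c/\Cap^\e(\Gamma)$. Divide a minimizer by its
energy. By \eqref{euler}, we get a measure $\mu$ on $\Gamma_n$, of total mass
$|\mu|\le C\,\Cap^\e(\Gamma)$, such that
\begin{equation}\label{pot}
 \sum_{j=j_0}^na_j(w)\ge1\quad\text{for all }w\in\Gamma_n,
 \qquad\text{where }a_j(w)=r_j^{-d}\mu(\cA_j(w)).
\end{equation}
By Lemma \ref{A1}(d), it suffices to bound the hitting probability by
$B|\mu|$, uniformly in $n$.

\medskip\noindent\emph{Step 2: weights and a stopping time.}
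For $w\in\Gamma_n$ let $\omega_{j_0}=1$, and let
$\omega_{j+1}=\omega_j/(1-\omega_ja_j)$ as long as $\omega_ja_j<1/4$. Thus
$1/\omega_j=1-\sum_{i<j}a_i$. By \eqref{pot}, there is a first index
$\ell=\ell(w)\le n$ with $\omega_\ell a_\ell\ge1/4$. Up to that index,
\begin{equation}\label{slow}
 \omega_j\le\omega_{j+1}\le\tfrac43\omega_j,\qquad r_j\le\omega_j^{-2}.
\end{equation}
For $w'\in\Gamma_n$ and $j_0\le j\le n$ put
\[
 \bar\omega_j(w')=\max\{\omega_i(w):w\in\Gamma_n,\ j_0\le i\le j\wedge\ell(w),\
 D(w,w')\le r_i\}.
\]
Again $\bar\omega_{j_0}=1$ and
$\bar\omega_j\le\bar\omega_{j+1}\le\frac43\bar\omega_j$. Define
\[
 \Sigma_s=\int\Big(1+\sum_{j=j_0+1}^n(\bar\omega_j-\bar\omega_{j-1})(w')\,
 \1_{\{s\ge s_j(p')\}}\Big)h_s(w')\,\mu(dw'),
\]
and $\tau=T\wedge\inf\{s:\Sigma_s\ge\lambda\}$. The constant $\lambda>0$ is
chosen in Step 3. Since $\Sigma_0\le B|\mu|$, there is nothing to prove unless
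$\Sigma_0<\lambda$. The process $\Sigma$ is right-continuous and jumps by
factors of at most $4/3$, so $\Sigma_\tau\le2\lambda$. By \eqref{order}, if
$j\le\ell(w)$, $w'\in\cA_j(w)$ and $s\ge s_j(p)$, then the weight of $h_s(w')$
in $\Sigma_s$ is at least $\frac34\omega_j(w)$. Hence, for every
$w\in\Gamma_n$,
\begin{equation}\label{stop}
 \sum_{j=j_0}^{\ell(w)}\omega_j(w)\1_{\{\tau\ge s_j(p)\}}
 \int_{\cA_j(w)}h_\tau(w')\,\mu(dw')\le C\lambda.
\end{equation}

\medskip\noindent\emph{Step 3: the main estimate.}
We claim that for a suitable $\lambda$, all $w\in\Gamma_n$ and
$j_0\le j\le\ell(w)$,
\begin{equation}\label{key}
 \E[\Pi_j;\tau\ge s_j]\le B\,\omega_j^{-2}.
\end{equation}
Fix $w$, and let $f^*=\max_{j\le\ell(w)}\omega_j^2f_j<\infty$. By \eqref{ly1}
and \eqref{slow},
\begin{equation}\label{pre}
 \E[\Pi_j;\tau\ge s_j]\le(B+Cf^*)\,\omega_j^{-2},
\end{equation}
so we must show that $f^*\le B$. For $R\ge1$ let
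\[
 F_j=\{\tau\ge s_j,\ |Y_{s_j}|\le R,\ O_j\le R,\ \Xi_{s_j}\le r_j^{-1/2}\}.
\]
We always have $h_{s_j}\le Cr_j^{-d}$, and $h_{s_j}\le C\Pi_j/R$ if
$|Y_{s_j}|\vee O_j>R$. Using \eqref{pre} and \eqref{Xi}, we obtain
\begin{equation}\label{split}
 f_j\le Cr_j^{-d}\P(F_j)+(B+Cf^*/R)\,\omega_j^{-2}.
\end{equation}
Let $w'\in\cA_j(w)$. Then $\vartheta\ge(r_j/16)^2$, so
$\int_{s_j}^T\kappa_r\,dr\le C$ by \eqref{kappa}. Also $|Y'_{s_j}|\le CR$ on
$F_j$. Lemma \ref{pin}(c) gives
$\E[h_\tau h_\tau';F_j]\ge c_Rr_j^{-2d}\P(F_j)$. Multiply \eqref{stop} by
$h_\tau\1_{\{\tau\ge s_i\}}$, take expectations, and apply Lemma \ref{super}
to the right-hand side. The result is
\begin{equation}\label{kill}
 \sum_{j=i}^{\ell(w)}\omega_ja_j\,r_j^{-d}\P(F_j)\le C_R\lambda f_i.
\end{equation}

Now let $l\le\ell(w)$. By Lemma \ref{super}, $f_l\le Cf_j$ for all $j\le l$.
If $\omega_l<2$, then $\omega_l^2f_l\le Cf_{j_0}\le B$. Otherwise, let $i$ be
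the largest index with $\omega_i\le\omega_l/2$. Then
$\prod_{j=i}^{l-1}(1-\omega_ja_j)=\omega_i/\omega_l\in[\frac38,\frac12]$, so
$\frac12\le\sum_{j=i}^{l-1}\omega_ja_j\le1$. By \eqref{split} and
\eqref{kill},
\[
 f_l\le C\sum_{j=i}^{l-1}\omega_ja_jf_j
 \le C_R\lambda f_i+(B+Cf^*/R)\,\omega_i^{-2}.
\]
Altogether, $f^*\le(C_R\lambda+C/R)f^*+B$. Choose first $R$ and then $\lambda$
so that $C_R\lambda+C/R\le1/2$. These choices do not depend on $\delta$, $n$,
$\Gamma$ or $w$, and \eqref{key} follows.

\medskip\noindent\emph{Step 4: stopping is unlikely.}
Fix $w'\in\Gamma_n$ and $j>j_0$. Let $(w,i)$ attain the maximum that defines
$\bar\omega_{j-1}(w')$. At the time $s=s_i(p)\le s_j(p')$ we have
$1+|Y_s|\le C(1+|Y_s'|)(1+O_i)$, and so $h_s'\le C\Pi_i(w)$. Lemma \ref{super}
and \eqref{key} give
\[
 \E[h_\tau';\tau\ge s_j(p')]\le\E[h_\tau';\tau\ge s]
 \le B\,\bar\omega_{j-1}(w')^{-2}.
\]
Lemma \ref{super} also gives $\E h'_\tau\le B$, since $h'\le B$ up to time
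$s_{j_0}(p')$. Finally,
$\sum_j(\bar\omega_j-\bar\omega_{j-1})\bar\omega_{j-1}^{-2}\le4/3$. Therefore
$\P\{\tau<T\}\le\lambda^{-1}\E\Sigma_\tau\le B|\mu|$.

\medskip\noindent\emph{Step 5: hitting without stopping is unlikely.}
Let $w\in\Gamma_n$ and $\ell=\ell(w)$. Since $\omega_\ell a_\ell\ge1/4$, we
have $r_\ell^d\le4\omega_\ell\,\mu(\mathscr B(w,r_\ell/4))$. By \eqref{ly2}
and \eqref{key},
\[
 \P\{\Gr u\cap\mathscr B(w,r_\ell)\ne\varnothing,\ \tau=T\}
 \le Br_\ell^d\omega_\ell^{-2}\le B\,\mu(\mathscr B(w,r_\ell/4)).
\]
The finitely many balls $\mathscr B(w,r_{\ell(w)}/4)$ cover $\Gamma$. By
Vitali's lemma, a disjoint subfamily covers $\Gamma$ once its radii are
tripled. Summing over this subfamily, we get
$\P\{\Gr u\cap\Gamma\ne\varnothing,\tau=T\}\le B|\mu|$. Together with Step 4,
this proves the theorem.
\end{proof}

\section{The case of weakly dependent solutions}\label{s4}

We first turn Theorem \ref{upper} into an $L^2$ maximal inequality. Such an
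inequality can be applied to one variable at a time, as in the proof of
Cairoli's inequality.

Let $\mathsf X(t,x)$ be the sum of an $\R^d$-valued fractional Brownian motion
of index $1/4$ in $t$ and an independent Brownian motion in $x$, defined on an
auxiliary probability space. Its increments have covariance $\Delta(p,p')I_d$.
Let $\mathfrak m$ be the product of Lebesgue measure $dy$ on $\R^d$ and the
law of $\mathsf X$. The non-negative functions
$\Phi_w=g_{\e/2}(y+\mathsf X(p)-z)$ satisfy
\begin{equation}\label{gram}
 \langle\Phi_w,\Phi_{w'}\rangle=\cK_\e(w,w')\qquad\text{in }L^2(\mathfrak m).
\end{equation}
In particular, $w\mapsto\Phi_w$ is bounded and uniformly continuous.

\begin{proposition}\label{maximal}
Under the hypotheses of Theorem \ref{upper}, for all non-negative
$f\in L^2(\mathfrak m)$,
\[
 \E\Big[\sup_{w\in\Gr u\cap S(\delta,M)}\langle f,\Phi_w\rangle^2\Big]
 \le C\delta^{-\beta}\|f\|^2\qquad(\sup\varnothing=0).
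\]
\end{proposition}

\begin{proof}
We follow the classical proof of the capacitary strong type inequality
(\textsc{Hansson} \cite{Han}; see also \cite[Section 7.1]{AH}). For
$j\in\mathbb Z$ let
$\Gamma_j=\{w\in S(\delta,M):\langle f,\Phi_w\rangle\ge2^j\}$. The sum
$\Sigma=\sum_j4^j\Cap(\Gamma_j)$ is finite, because $\Gamma_j$ is empty for
large $j$. Lemma \ref{A2} provides a measure $\nu_j$ on $\Gamma_j$, of mass
$\Cap(\Gamma_j)$, whose $\cK_\e$-potential is everywhere at most $C$. By
\eqref{gram},
\[
 \Sigma\le\Big\langle f,\sum_j2^j\!\int\Phi_w\,\nu_j(dw)\Big\rangle
 \le\|f\|\Big(2C\sum_{i\le j}2^{i+j}\Cap(\Gamma_j)\Big)^{1/2}
 \le C\|f\|\,\Sigma^{1/2}.
\]
Thus $\Sigma\le C\|f\|^2$. Apply Theorem \ref{upper} to each $\Gamma_j$.
\end{proof}

For $F\in L^2(\mathfrak m^{\otimes k})$ write
$\hat F(\bw)=\langle F,\Phi_{w_1}\otimes\dots\otimes\Phi_{w_k}\rangle$. Let
$\mu$ minimize $\cE_\e$ among probability measures on a compact set $\Gamma$.
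By \eqref{euler}, the function
$F_\Gamma=\Cap^\e(\Gamma)\int\Phi_{w_1}\otimes\dots\otimes\Phi_{w_k}\,d\mu$
satisfies
\begin{equation}\label{FG}
 F_\Gamma\ge0,\qquad\hat F_\Gamma\ge1\text{ on }\Gamma,\qquad
 \|F_\Gamma\|^2=\Cap^\e(\Gamma).
\end{equation}

Now let $U^1,\dots,U^k$ be continuous adapted fields, and let $L$ be a process
such that $L_0=0$ and $e^{-L}$ is a martingale. We make two hypotheses.
\begin{description}
\item[B1.] For $\Q=\P$ or for $\Q=e^{-L_T}\P$, there is an $\R^{kd}$-valued
$(\cF_t)$-white noise $(\tilde W^1,\dots,\tilde W^k)$ under $\Q$ such that
$U^i$ solves \eqref{spde} with noise $\tilde W^i$ and $b\equiv0$.
\item[B2.] There are constants $A_q$ and an adapted process $Z$, with $Z_0=1$
and $Z_t\ge1\vee\max_i[U^i(t,\cdot)]$, such that under $\P$, for all $q$ and
all $s<t$,
\[
 \|(Z_t-Z_s)^+\|_{q,s}\le A_qZ_s(t-s)^{1/10},\qquad
 \|L_t-L_s\|_{q,s}\le A_qZ_s^2(t-s)^{1/2}.
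\]
\end{description}

\begin{theorem}\label{transfer}
Assume {\bf B1} and {\bf B2}, and fix $t_0,M>0$. For non-negative
$F\in L^2(\mathfrak m^{\otimes k})$, let $\cH$ be the event that
$\hat F\ge1/2$ somewhere on $\prod_i(\Gr U^i\cap S(t_0,M))$. Then for all
$K\ge1$,
\[
 \P(\cH)\le C\|F\|^2,\qquad\P(\cH\cap\{L_T>K\})\le CK^{-1}\|F\|^2.
\]
The constant $C$ depends on the processes only through the $A_q$.
\end{theorem}

\begin{proof}
Let $\nu=4k$ and $\delta_j=T\nu^{-20j}$. We consider only $j\ge j_1$, where
$j_1$ is a large constant; in particular $\delta_j\le1\wedge(t_0/2)$. The
$j$-grid consists of the multiples of $\delta_j$ in $[0,T]$. Let
$\mathscr G_j$ be the event that
\begin{itemize}
\item[(i)] the increments of $L$ and of $\log Z$ between consecutive points of
the $j$-grid are all at most $\nu^{-j}$; and
\item[(ii)] $Z_s\le\delta_j^{-1/32}$ at all points $s$ of the $j$-grid.
\end{itemize}
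By {\bf B2} and Markov's inequality, $\P(\mathscr G_j)\to1$. We shall prove
that
\begin{equation}\label{levels}
 \P(\cH\cap\mathscr G_j)\le C\delta_j^{-k-k\beta}\|F\|^2,\qquad
 \P(\cH\cap\mathscr G_j\cap\mathscr G_{j-1}^c)\le C\delta_j\|F\|^2 .
\end{equation}
These bounds suffice. Indeed, on $\mathscr G_j^c$ there is almost surely a
first $j'>j$ for which $\mathscr G_{j'}$ occurs, so
$\P(\cH\cap\mathscr G_j^c)\le C\delta_j\|F\|^2$. Taking $j=j_1$ gives the first
assertion. On $\mathscr G_j$ we have $L_T\le T/\delta_j$. The second assertion
follows for large $K$ by taking the largest $j$ with $T/\delta_j\le K$, and
for bounded $K$ it follows from the first.

\medskip\noindent\emph{The first bound in \eqref{levels}.}
Fix intervals $I_1,\dots,I_k$ between consecutive points of the $j$-grid, each
meeting $[t_0,T]$. There are at most $C\delta_j^{-k}$ choices. After
relabelling, the $I_i$ are in non-decreasing order. Let $\cM_i$ be the
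operator
\[
 f\mapsto\sup\{\langle f,\Phi_w\rangle:w\in\Gr U^i\cap S(t_0,M),\ t\in I_i\},
\]
acting on the $i$th variable of a non-negative function. Since $\Phi_w\ge0$,
if $\cH$ is realized with $t_i\in I_i$ for all $i$, then
$\cM_k\cdots\cM_1F\ge1/2$.

Take the union of the $I_i$ and of the grid intervals that immediately precede
them, and call its connected components \emph{blocks}. There are at most $k$
blocks, made of at most $2k$ grid intervals in total. Suppose that the block
$[s,s']$ contains exactly $I_i,\dots,I_l$. These intervals lie in
$[s+\delta_j,s']$, and $F'=\cM_{i-1}\cdots\cM_1F$ is $\cF_s$-measurable. By
pathwise uniqueness, under $\Q$ and given $\cF_s$, the fields evolve after
time $s$ as independent solutions started from their current profiles. Apply
Proposition \ref{maximal} and Fubini's theorem to one field at a time. On
$\{Z_s\le\delta_j^{-1/32}\}$ we obtain
\begin{equation}\label{block}
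\begin{split}
 \E\big[\|\cM_l\cdots\cM_iF'\|^2\1_{\{L_{s'}-L_s\le1\}}\bigm|\cF_s\big]
 &\le e\,\E^\Q\big[\|\cM_l\cdots\cM_iF'\|^2\bigm|\cF_s\big]\\
 &\le(C\delta_j^{-\beta})^{l-i+1}\|F'\|^2,
\end{split}
\end{equation}
where each norm is in the variables that remain. The conditions on $Z$ and $L$
hold for every block on $\mathscr G_j$. Using \eqref{block} from the last
block back to the first, we get
$\E[(\cM_k\cdots\cM_1F)^2;\mathscr G_j]\le C\delta_j^{-k\beta}\|F\|^2$. This
proves the first bound.

\medskip\noindent\emph{The second bound in \eqref{levels}.}
For points $s<s'$ of the $j$-grid, let $\mathscr R_{s,s'}$ be the event that
at least one of the following holds:
\begin{itemize}
\item $s'-s\le\delta_{j-1}$ and
$\max(L_{s'}-L_s,\,\log(Z_{s'}/Z_s))\ge\nu^{-j}$;
\item $Z_{s'}/Z_s\ge\delta_j^{-1/(64(k+1))}$.
\end{itemize}
Since $\nu^{-j}\asymp\delta_j^{1/20}$, {\bf B2} shows that for every $q$,
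\begin{equation}\label{rare}
 \P(\mathscr R_{s,s'}\mid\cF_s)\le C_q\delta_j^q
 \qquad\text{on }\{Z_s\le\delta_j^{-1/32}\}.
\end{equation}

We claim that on $\mathscr G_j\cap\mathscr G_{j-1}^c$, some
$\mathscr R_{s,s'}$ occurs with $]s,s'[$ disjoint from the blocks. Removing
the blocks from an interval with endpoints in the $j$-grid leaves at most
$k+1$ intervals. On $\mathscr G_j$, the removed part contributes at most
$2k\nu^{-j}=\frac12\nu^{1-j}$ to the increment of $L$ or of $\log Z$. If (i)
fails on an interval of the $(j-1)$-grid, then one of its remaining pieces has
increment at least $\nu^{1-j}/(2k+2)\ge\nu^{-j}$. If (ii) fails at a point $r$
of the $(j-1)$-grid, then one of the remaining pieces of $[0,r]$ satisfies
\[
 \log\frac{Z_{s'}}{Z_s}\ge\frac1{k+1}\Big(\frac1{32}\log\frac1{\delta_{j-1}}-1\Big)
 \ge\frac{\log(1/\delta_j)}{64(k+1)},
\]
because $j_1$ is large. This proves the claim.

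For each of the at most $C\delta_j^{-2}$ such pairs $(s,s')$, repeat the
successive conditioning above, and insert \eqref{rare} when the interval
$[s,s']$ is reached. Summing over all choices gives
\[
 \P(\cH\cap\mathscr G_j\cap\mathscr G_{j-1}^c)
 \le C_q\delta_j^{q-2-k-k\beta}\|F\|^2 .
\]
It remains to take $q$ large.
\end{proof}

\section{The case of a single solution}\label{s5}

We now compare one solution on $k$ disjoint rectangles with $k$ independent
solutions. For the linear equation, absolute continuity arguments of this kind
are used in \cite{MT}. Here we use a feedback drift and remove it by
Girsanov's theorem, as in the asymptotic coupling method of \textsc{Hairer}
\cite{Hai}. The strength of our feedback becomes very large near the
rectangles, while its cost stays bounded.

Fix disjoint non-degenerate closed rectangles
$R_1,\dots,R_k\subset[t_0,T]\times[0,1]$, and a Borel partition
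$\cO_1,\dots,\cO_k$ of $[0,T]\times[0,1]$ in which $\cO_i$ is a relative
neighbourhood of $R_i$. Choose smooth functions $0\le\rho_i\le1$ that vanish
on $R_i$, equal $1$ outside a compact subset of the relative interior of
$\cO_i$, and satisfy the Neumann condition. For $\eta\in\,]0,1]$ put
\[
 \chi_i=(\rho_i+\eta)^{-4},\qquad
 \lambda_i=|\partial_t\chi_i+\partial_x^2\chi_i|/\chi_i .
\]
Then $\lambda_i^2\le C\chi_i$, uniformly in $\eta$. Outside $\cO_i$ we have
$\lambda_i=0$ and $\chi_i\le1$.

Let $W^1,\dots,W^k$ be independent white noises, and let
$W=\sum_i\1_{\cO_i}W^i$. Any white noise $W$ has such a representation on an
enlarged probability space. We consider two systems $(u,U^1,\dots,U^k)$, with
zero initial data and Neumann conditions. In both, $V^i=U^i-u$.

\medskip\noindent\emph{System 1.} The field $u$ solves \eqref{spde}, and
\[
 \partial_tU^i=\partial_x^2U^i+\sigma(U^i)\dot W^i+b(u)-\lambda_iV^i,\qquad
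 \gamma^i:=\sigma(U^i)^{-1}(b(u)-\lambda_iV^i).
\]
\emph{System 2.} Each $U^i$ solves \eqref{spde} with noise $W^i$ and
$b\equiv0$, and
\[
 \partial_tu=\partial_x^2u+\sigma(u)\dot W+\sum_j\lambda_jV^j,\qquad
 \gamma^i:=\1_{\cO_i}\,\sigma(u)^{-1}(\lambda_iV^i-b(u)).
\]
For fixed $\eta$, each displayed equation is Lipschitz in its unknown, and so
has a unique solution. In both systems let
\[
 L_t=\sum_i\Big(\int_0^t\!\!\int_0^1\gamma^i\cdot dW^i
 +\frac12\int_0^t\|\gamma^i(r,\cdot)\|^2dr\Big).
\]
The noise coefficients are bounded and the drifts grow linearly. So, for fixed
$\eta$, the suprema of all the fields have Gaussian tails, and Novikov's
condition on short intervals shows that $e^{-L}$ is a martingale. By
Girsanov's theorem, System 1 satisfies {\bf B1} with $\Q=e^{-L_T}\P$. System 2
satisfies {\bf B1} with $\Q=\P$, and its field $u$ solves \eqref{spde} under
$e^{-L_T}\P$.

\begin{proposition}\label{couple}
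Both systems satisfy {\bf B2} with constants independent of $\eta$. In both,
$\max_i\sup_{R_i}|U^i-u|\to0$ in $\P$-probability as $\eta\to0$.
\end{proposition}

\begin{proof}
Let $\|f\|_{(i,t)}^2=\int_0^1\chi_i(t,x)|f(x)|^2dx$ and
$\Theta_t=1+\sum_i\|V^i(t,\cdot)\|_{(i,t)}$. Then
\begin{equation}\label{cost}
 \|\lambda_iV^i(t,\cdot)\|+\|\gamma^i(t,\cdot)\|\le C\Theta_t .
\end{equation}
In both systems,
\[
 (\partial_t-\partial_x^2+\lambda_i)V^i=f^i+\sigma(U^i)\dot W^i-\sigma(u)\dot W,
\]
where $f^i=0$ or $f^i=-\sum_{j\ne i}\lambda_jV^j$. As $f^i$ vanishes on
$\cO_i$, we have $\|f^i(r,\cdot)\|_{(i,r)}\le C\Theta_r$. Let $n^i(r,y)$ be
the norm of the matrix that multiplies $(\dot W^1,\dots,\dot W^k)$ in this
equation. On $\cO_i$ we have $W=W^i$, so $n^i\le C|V^i|$ there. Elsewhere
$n^i\le C$. Thus $\|n^i(r,\cdot)\|_{(i,r)}\le C\Theta_r$ as well.

Let $G^i(t,x;r,y)$ be the Neumann fundamental solution of
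$\partial_t-\partial_x^2+\lambda_i$. It satisfies
\[
 0\le G^i(t,x;r,y)\le G_{t-r}(x,y),\qquad
 \int_0^1\chi_i(t,x)G^i(t,x;r,y)\,dx\le\chi_i(r,y).
\]
The second inequality holds because the $t$-derivative of its left-hand side
is $\int(\partial_t\chi_i+\partial_x^2\chi_i-\lambda_i\chi_i)G^i\,dx\le0$. By
Jensen's inequality, $G^i$ is a contraction from $\|\cdot\|_{(i,r)}$ to
$\|\cdot\|_{(i,t)}$. Moreover,
$\int\chi_i(t,x)(G^i)^2dx\le C(t-r)^{-1/2}\chi_i(r,y)$. Write the equation for
$V^i$ in mild form with the kernel $G^i$, starting at time $s$. Burkholder's
inequality in the Hilbert space $L^2(\chi_i(t,x)\,dx)$ gives
\[
 \|(\Theta_t-\Theta_s)^+\|_{q,s}^2
 \le C_q\int_s^t(t-r)^{-1/2}\|\Theta_r\|_{q,s}^2\,dr .
\]
These quantities are finite for fixed $\eta$. The singular form of Gronwall's
lemma yields, uniformly in $\eta$,
\begin{equation}\label{Theta}
 \|\Theta_t\|_{q,s}\le C_q\Theta_s,\qquad
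 \|(\Theta_t-\Theta_s)^+\|_{q,s}\le C_q\Theta_s(t-s)^{1/4}.
\end{equation}

By \eqref{cost} and \eqref{Theta},
$\|L_t-L_s\|_{q,s}\le C_q\Theta_s^2(t-s)^{1/2}$. The drift of $U^i$ has
$L^2$-norm at most $C\Theta_r$, and \eqref{heat} implies
$[\int G_\ell(\cdot,y)f(y)\,dy]\le C\ell^{-3/4}\|f\|$. Together with
\eqref{conv}, this gives
\[
 \big\|([U^i(t,\cdot)]-[U^i(s,\cdot)])^+\big\|_{q,s}\le C_q\Theta_s(t-s)^{1/10}.
\]
So {\bf B2} holds with $Z_t=\Theta_t+\sum_i[U^i(t,\cdot)]$.

Finally, $\chi_i=\eta^{-4}$ on $R_i$, so $\E\iint_{R_i}|V^i|^2\le C\eta^4$.
All the fields solve heat equations with bounded noise coefficient and with
drift bounded in $L^q(\Omega;L^2[0,1])$, uniformly in time and in $\eta$. By
Kolmogorov's criterion, their laws are tight in the uniform topology. Hence
$V^i\to0$ uniformly on $R_i$, in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The set $\mathscr C$ is covered by a finite number $m$ of sets
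$\prod_i(R_i\times[-M,M]^d)$, with rectangles as above. A probability measure
on $\Gamma$ gives mass at least $1/m$ to one of them. So one of the
corresponding pieces of $\Gamma$ has capacity at least $m^{-2}\Cap(\Gamma)$,
and none has capacity more than $\Cap(\Gamma)$. We may therefore assume that
$\Gamma$ is a non-empty compact subset of one such product. We apply Theorem
\ref{transfer} to the function $F_\Gamma$ of \eqref{FG}, with $M+1$ in place
of $M$.

For the upper bound, use System 1. If $u$ hits $\Gamma$ and
$\max_i\sup_{R_i}|U^i-u|$ is smaller than a constant that depends on
$F_\Gamma$, then $\cH$ occurs. Letting $\eta\to0$, we get
$\P\{u\text{ hits }\Gamma\}\le C\,\Cap^\e(\Gamma)$. Now let $\e\to0$ and use
Lemma \ref{A1}(d).

For the lower bound, suppose that $\Cap(\Gamma)>0$, and fix $\e$ with
$\Cap^\e(\Gamma)\le2\Cap(\Gamma)$. Use System 2, and let $\cH_0\subset\cH$ be
the event that $\prod_i\Gr U^i$ meets $\Gamma$. By Theorems \ref{lower} and
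\ref{transfer}, there is a constant $K$, independent of $\Gamma$ and $\eta$,
such that
\[
 \P(\cH_0\cap\{L_T\le K\})\ge(c-2C/K)\Cap(\Gamma)\ge\tfrac c2\Cap(\Gamma).
\]
Let $\Gamma'$ be a closed neighbourhood of $\Gamma$. By uniqueness in law and
Proposition \ref{couple}, the probability that a solution of \eqref{spde} hits
$\Gamma'$ equals
\[
 \E[e^{-L_T};u\text{ hits }\Gamma']\ge e^{-K}\big(\tfrac c2\Cap(\Gamma)-o(1)\big)
 \qquad(\eta\to0).
\]
Let $\eta\to0$, and then let $\Gamma'$ decrease to $\Gamma$. The graph is
compact, so the lower bound follows. The statement on polar sets follows
because $\mathscr D_k$ is $\sigma$-compact.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $E$ be $I\times J$, $\{t\}\times J$ or $I\times\{x\}$, with its Lebesgue
measure, and let $Q$ be $6$, $2$ or $4$ respectively. The pairs in $E^2$ with
$\Delta(p,p')\le r^2$ have measure comparable to $r^Q$ for small $r$. Hence,
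for $\varrho>0$ and $z$ in bounded sets,
\begin{equation}\label{avg}
 \int_E\int_Eg_{\varrho^2+\Delta(p,p')}(z)\,dp\,dp'
 \asymp{\rm K}_{d-Q}(\varrho+|z|).
\end{equation}
For the upper bound here, use $g_v(z)\le C(v+|z|^2)^{-d/2}$. For the lower
bound, keep only the pairs with $\Delta\ge c(\varrho+|z|)^2$. Lemma \ref{A3}
and monotone convergence give $\Cap(E\times A)\asymp\Cap_{d-Q}(A)$ for compact
$A\subset[-M,M]^d$. Apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
By countable unions and inner regularity, it suffices to consider compact $A$
and $F$ and the sets
\[
 \{((p_i,z))_{i\le k}:p_i\in R_i,\ z\in A\},\qquad
 \{((t,x_i,z))_{i\le k}:x_i\in J_i,\ z\in[-M,M]^d,\ t\in F\},
\]
with disjoint rectangles $R_i$ and disjoint intervals $J_i$. We use Lemma
\ref{A3}. In (a), integrating out the $p_i$ by \eqref{avg} leaves a kernel
comparable to ${\rm K}_{d-6}(\sqrt\e+|z-z'|)^k$. In (b), put
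$\varrho^2=\e+|t-t'|^{1/2}$. Integrating out the $x_i$ gives a kernel
comparable to ${\rm K}_{d-2}(\varrho+|z-z'|)^k$, and integrating out $z,z'$
then gives one comparable to ${\rm K}_{k(d-2)-d}(\varrho)$. As
$\e\downarrow0$, the latter increases to a kernel comparable to
${\rm K}_{((k-1)d-2k)/4}(|t-t'|)$. Theorem \ref{main} completes the proof.
\end{proof}

\appendix
\section{Appendix: On Thermal Energy}

We use the following elementary fact. Let $K$ be a continuous symmetric kernel
on a compact set, and let the probability measure $\mu$ minimize
$\iint K\,d\mu\,d\mu$. Perturbing $\mu$ by a point mass shows that
\begin{equation}\label{euler}
 \int K(w,w')\,\mu(dw')\ge\iint K\,d\mu\,d\mu
 \quad\text{on the set, with equality on }\operatorname{supp}\mu .
\end{equation}
The Fourier argument in the next lemma follows those of \cite{KX,LX25}.

\begin{lemma}\label{A1}
\begin{itemize}
\item[\rm(a)] $\cE_\e$ is a non-negative definite quadratic form on finite
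signed measures, and it increases as $\e$ decreases.
\item[\rm(b)] If $\lambda\ge\lambda'>0$, then
$\cE_{\e,\lambda}\le C(\lambda/\lambda')^{2k}\cE_{\e,\lambda'}$.
\item[\rm(c)] If $k=1$, $\mu\ge0$ and $\vartheta=\Delta(p,p')+\e$, then
$\cE_\e(\mu)\le C\iint\vartheta^{-d/2}\1_{\{|z-z'|^2\le\vartheta\}}\,d\mu\,d\mu$.
\item[\rm(d)] If $\Gamma$ is compact, then
$\Cap^\e(\Gamma)\downarrow\Cap(\Gamma)$ as $\e\downarrow0$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $e^{-\beta(|t|^{1/2}+|x|)}$ is the Fourier transform of the
product $\phi_\beta$ of a symmetric $\frac12$-stable density and a Cauchy
density. By scaling and the known tails of these densities,
\[
 \phi_\beta(\tau,y)\asymp\beta^2(\beta^2+|\tau|)^{-3/2}(\beta^2+y^2)^{-1}.
\]
Each factor of $\cK_{\e,\lambda}$ is the Fourier transform of the non-negative
function
\[
 (\tau,y,\xi)\mapsto(2\pi)^{-d}e^{-\lambda\e|\xi|^2/2}
 \phi_{\lambda|\xi|^2/2}(\tau,y).
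\]
So $\cE_{\e,\lambda}(\mu)$ is the integral of $|\hat\mu|^2$ against a product
of $k$ such functions. This proves (a) and (b).

If $\lambda\le1/2$ and $|z|^2>\vartheta$, then
$g_{\lambda\vartheta}(z)\le\lambda^{-d/2}e^{-1/(4\lambda)}g_\vartheta(z)$. By
(b),
\[
 \cE_\e(\mu)\le C\lambda^{-2}\cE_{\e,\lambda}(\mu)
 \le C\lambda^{-2-d/2}\Big(\iint\vartheta^{-d/2}\1_{\{|z-z'|^2\le\vartheta\}}
 \,d\mu\,d\mu+e^{-1/(4\lambda)}\cE_\e(\mu)\Big).
\]
For small $\lambda$ the last term can be absorbed, which gives (c).

For (d), let $\mu$ be a weak limit of minimizers $\mu_\e$ along a sequence
$\e\downarrow0$. For each $\e'$, part (a) gives
$\cE_{\e'}(\mu)=\lim\cE_{\e'}(\mu_\e)\le\lim1/\Cap^\e(\Gamma)$. Thus
$\Cap(\Gamma)\ge\lim\Cap^\e(\Gamma)$. The reverse inequality is clear from
\eqref{capdef}.
\end{proof}

\begin{lemma}\label{A2}
Let $k=1$ and let $\Gamma$ be compact. For each $\e$ there is a measure $\nu$
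on $\Gamma$, of mass $\Cap(\Gamma)$, with $\int\cK_\e(w,w')\,\nu(dw')\le C$
for all $w$. The constant depends only on $d$.
\end{lemma}

\begin{proof}
Let $\nu$ be $\Cap(\Gamma)$ times a probability measure that minimizes
$\cE_{\e,3}$. By \eqref{euler} and Lemma \ref{A1}(b), the
$\cK_{\e,3}$-potential of $\nu$ is at most $C$ on $\operatorname{supp}\nu$.
Suppose that $\nu\ne0$. Given $w$, let $w^*$ be a $D$-nearest point of the
support, and let $r=D(w,w^*)$. We split the support in two, according to the
size of $\vartheta=\Delta(p,p')+\e$.

If $\vartheta\ge4r^2$, then
$\Delta(p^*,p')+\e\in[\frac34\vartheta,\frac54\vartheta]$ and
$|z^*-z'|^2\le2|z-z'|^2+\vartheta/2$. Hence
$\cK_\e(w,w')\le C\cK_{\e,3}(w^*,w')$, and these points contribute at most
$C$.

If $\vartheta<4r^2$, then $\e<4r^2$. Since $D(w,w')\ge r$, either
$\vartheta\ge r^2$ or $|z-z'|\ge r$. In both cases,
\[
 \cK_\e(w,w')\le Cr^{-d}e^{-|z-z'|^2/(16r^2)} .
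\]
Group these points according to the lattice cube of side $r$ that contains
$z'$. It suffices to show that $\nu(V)\le Cr^d$ for each group $V$. Such a
group has $D$-diameter at most $Cr$. Pick $(p^\circ,z^\circ)\in V$ and, in the
notation of \eqref{gram}, let
$f=\1\{|y+\mathsf X(p^\circ)-z^\circ|\le C_1r\}$. Then $\|f\|^2=Cr^d$. Also,
$\langle f,\Phi_{w'}\rangle$ is the probability that a Gaussian vector with
mean $z'-z^\circ$ and covariance $(\Delta(p^\circ,p')+\e/2)I_d$ has norm at
most $C_1r$. For large $C_1$, this is at least $1/2$ on $V$. By the
Cauchy--Schwarz inequality and the bound $\cK_\e\le3^{d/2}\cK_{\e,3}$,
\[
 \nu(V)^2\le4\|f\|^2\,\cE_\e(\nu|_V)\le Cr^d\nu(V).\qedhere
\]
\end{proof}

\begin{lemma}\label{A3}
Let $\iota:\R^m\times\R^{m'}\to(\R^{2+d})^k$ be affine and injective. Let
$B\subset\R^m$ be a non-degenerate closed box, and let $A\subset\R^{m'}$ be
compact. With constants that depend only on $B$,
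\[
 \frac1{\Cap(\iota(B\times A))}\asymp\inf_\nu\sup_\e
 \iint\nu(dy)\,\nu(dy')\int_B\int_B\cK_\e(\iota(a,y),\iota(a',y'))\,da\,da',
\]
where $\nu$ ranges over the probability measures on $A$.
\end{lemma}

\begin{proof}
Product measures give one inequality. For the other, let $\mu$ be a
probability measure on $B\times A$ with second marginal $\nu$. Average its
translates by $(a,0)$, with $a$ uniform in $B-B$. The energy is translation
invariant and, by Lemma \ref{A1}(a), convex, so averaging does not increase
it. The averaged measure dominates $|B-B|^{-1}\1_B(a)\,da\,\nu(dy)$, and the
kernel is non-negative. This proves the lemma.
\end{proof}

\end{document}
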